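\documentclass[journal]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Mor}{\mathcal{M}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{How Much Communication Can Computation Replace in Deterministic Distributed Optimization?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When communication is expensive, a distributed optimization method should communicate less and compute more. How far can this exchange be pushed? Classical lower bounds do not say, because they fail once an agent evaluates more gradients than there are variables.

We determine the exchange rate for deterministic algorithms. Two agents who hold smooth strongly convex functions on $\R^p$ with condition number $\kappa$, and who make $Q$ local oracle calls each, need $\Theta(\min\{\sqrt\kappa,\,p/\log Q\}\log(1/\epsilon))$ communication steps to reach a high accuracy $\epsilon$. This holds for all $Q$ from a fixed polynomial to an exponential in $p$. The lower bound allows messages of unlimited length, exact solution of convex local subproblems and derivatives of all orders. The upper bound comes from a new cutting-plane method. On paths, cycles, grids and complete graphs, we obtain the optimal combined cost of communication and computation up to a logarithmic factor. Finally, we resolve the deterministic case of Nemirovski's question on parallel convex optimization at inverse polynomial accuracy: with polynomially many queries per round, the number of rounds must be nearly linear in the dimension.
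\end{abstract}

\begin{IEEEkeywords}
Distributed Optimization, Communication, Lower Bounds, Parallel Optimization, Cutting-Plane Methods
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{M}{any} tasks in learning, estimation and control require $n$ agents on a connected network to solve
\begin{align}\label{eq:prob}
\min_{x\in\R^p}\quad h(x)=\sum_{i=1}^n f_i(x),
\end{align}
where the convex function $f_i$ is accessible only to agent $i$. The agents alternate between computing with their own functions and communicating with their neighbors. Berahas, Bollapragada, Keskar and Wei \cite{BBKW} proposed to judge a method with $\tau_c$ communication steps and $\tau_g$ computation steps by
\begin{align}\label{eq:cost}
\text{Cost}=c_c\tau_c+c_g\tau_g,
\end{align}
where the prices $c_c$ and $c_g$ depend on the application. Their NEAR-DGD$^+$ method has $\tau_g=\mathcal O(\log(1/\epsilon))$ and $\tau_c=\mathcal O(\log^2(1/\epsilon))$. They asked how the two kinds of steps should be adapted to the environment.

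Behind this lies the question of the smallest cost that any method can attain. The hard case is that of cheap computation. An agent with polynomially many gradients between messages can span the whole space, learn a quadratic completely, or build a detailed model of its function and send it. We show that, for deterministic methods, all of this saves at most a logarithmic factor in communication. For two agents we also show that this factor can be saved.

\subsection{Literature Review}

For smooth strongly convex problems, Arjevani and Shamir \cite{AS} proved a lower bound of $\Omega(\sqrt\kappa\log(1/\epsilon))$ rounds, and Scaman et al.\ \cite{Scaman} added the dependence on the network. Kovalev, Salim and Richt\'arik \cite{KSR} gave one method that matches both the communication and the gradient bound. These lower bounds restrict the iterates to a span generated by local operations, as do recent bounds for related problems \cite{KAK,LRS}. The hard instances of \cite{AS,Scaman} are quadratics, which an agent can identify from $p+1$ gradients. Woodworth and Srebro \cite{WS} avoid span assumptions, but need a dimension that grows polynomially with the length of the run.

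The dependence on the dimension has been studied mainly in the parallel model, where each round consists of $K$ simultaneous queries to one convex function. Cutting-plane methods use $\mathcal O(p\log(1/\epsilon))$ rounds with $K=1$ \cite{NY,Bubeck}. Nemirovski \cite{Nem94} asked how much a large $K$ can help, and proved that $\Omega((p/\log(2Kp))^{1/3}\log(1/\epsilon))$ rounds are necessary. Randomized algorithms and other norms were treated in \cite{BS,DG}. Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS} raised the exponent from $1/3$ to $1/2$. To our knowledge, no larger exponent has been published for polynomial $K$, even for deterministic algorithms. The parallel model is also weaker than ours, since our agents may query sequentially between messages.

Our lower bound borrows several ideas. These are the resisting oracle \cite{NY}, Nesterov's geometrically decaying solution \cite{Nesterov} and its division between two parties \cite{AS,Scaman}, the hiding of directions by near-orthogonality \cite{Nem94} behind a ``wall'' \cite{BJLLS}, and the smoothing of a maximum of affine functions \cite{GN}. The new ingredient is a wall built from the actual queries, whose errors do not accumulate from one round to the next. As in the lower bound for volume computation \cite{BF}, the argument depends on determinism. Our upper bound combines the center-of-gravity method with the linearization of monotonicity that underlies the Fitzpatrick function \cite{Fitz}.

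\subsection{Contributions}

\begin{itemize}
\item We prove a lower bound for all deterministic algorithms (Theorem \ref{thm:network}). For two agents starting from the origin, it reads
\begin{align*}
\frac{\|\hat x-x^\star\|}{\|x^\star\|}\ge
\Big(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}-\frac{100\log(6p\tau_g)}{p}\Big)^{\tau_c+1}.
\end{align*}
Both $\tau_c$ and $\tau_g$ may far exceed the dimension.
\item We give a two-agent method, DEEP-CUT$^K$, which multiplies the computation of a cutting-plane method by $\mathcal O(K)$ and divides its communication by $\Omega(\log K)$. The two results determine the trade-off up to constant factors (Corollary \ref{cor:exchange}).
\item We determine the minimum of \eqref{eq:cost} up to a logarithmic factor on standard networks, and on every network when $\kappa$ is large (Corollary \ref{cor:cost}).
\item We raise the exponent in Nemirovski's bound to the optimal value $1$ at inverse polynomial accuracy. We also show that the subgradient method is optimal among deterministic parallel methods for nearly $p$ rounds (Theorems \ref{thm:parhigh} and \ref{thm:parlow}).
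\end{itemize}

Section \ref{sec:model} defines the model and Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:lower} proves the lower bound and Section \ref{sec:upper} the upper bound. Section \ref{sec:parallel} treats the parallel model, and Section \ref{sec:final} discusses what remains open.

\section{Cost Framework}
\label{sec:model}

The network is a connected undirected graph with $n\ge2$ nodes and diameter $\Delta$.

\begin{assum}\label{as:main}
Each $f_i:\R^p\to\R$ is $\mu$-strongly convex and has an $L$-Lipschitz gradient. We write $\kappa=L/\mu$.
\end{assum}

An algorithm follows a schedule of $\tau_c$ communication steps and $\tau_g\ge1$ computation steps. The schedule may depend on the network, the prices, $p$, $\mu$, $L$ and $\epsilon$.
\begin{itemize}
\item In a \emph{communication step}, each agent sends arbitrary messages to its neighbors.
\item In a \emph{computation step}, each agent $i$ chooses a closed proper convex function $\psi$. It receives the minimizer $x$ of $f_i+\psi$ and the germ of $f_i$ at $x$.
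\end{itemize}
Two functions have the same germ at $x$ if they agree in some neighborhood of $x$. The germ thus determines the value and all derivatives that exist. Taking $\psi$ to be the indicator of a point, a quadratic or a linear function gives gradient, proximal and dual oracles, respectively. Our upper bounds use only values and gradients.

Every message and query is an arbitrary deterministic function of what the agent has seen. The output $\hat x$ may be any function of the final states of all agents. An algorithm is \emph{$\epsilon$-accurate} if $\|\hat x-x^\star\|\le\epsilon\|x^\star\|$ on every instance, where $x^\star$ solves \eqref{eq:prob}. We denote by $\text{Cost}^\star$ the least cost \eqref{eq:cost} of such an algorithm.

Agents that decide adaptively how many queries to make are covered by padding the schedule. This affects our bound on $\tau_c$ only inside a logarithm.

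\section{Preliminaries}
\label{sec:prelim}

\subsection{An Alternating Game}

Fix $k\ge3$ and let $\ell=k-1/k$. There are two unknown convex functions $\phi_+$ and $\phi_-$ on $\R^p$ with $\ell$-Lipschitz gradients. A single deterministic player seeks the minimizer $x^\star$ of
\begin{align}\label{eq:F}
F(x)=\phi_+(x)+\phi_-(x)+\|x\|^2/k .
\end{align}
The player makes $N\ge1$ sequential queries, divided in advance into $T$ consecutive \emph{stages}. In stage $t$ it may query only $\phi_\sigma$ with $\sigma=(-1)^t$. A query is a closed proper strongly convex function $\psi$. The answer is the minimizer of $\phi_\sigma+\psi$ and the germ of $\phi_\sigma$ there. After stage $T$, the player outputs $\hat x$.

\subsection{Moreau Envelopes}

For a convex function $H:\R^p\to\R$, let
\begin{align*}
\Mor[H](x)=\min_z\ H(z)+\tfrac\ell2\|x-z\|^2 .
\end{align*}
We use the following standard facts. The function $\Mor[H]$ is convex and has an $\ell$-Lipschitz gradient. The minimizing $z$, called the proximal point, depends continuously on $x$. It is characterized by
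\begin{align}\label{eq:prox}
\ell(x-z)\in\partial H(z),
\end{align}
and $\nabla\Mor[H](x)=\ell(x-z)$. Hence, if another convex function $H'$ agrees with $H$ near $z$, then $\Mor[H']$ agrees with $\Mor[H]$ near $x$.

\subsection{Classical Methods}

One computation step and $\Delta$ communication steps give every agent the value and gradient of $h$ at a common point. Restarted accelerated gradient descent is $\epsilon$-accurate after $\mathcal O(\sqrt\kappa\log(2/\epsilon))$ such evaluations \cite{Nesterov}. The center-of-gravity method, started from the ball of radius $\|\nabla h(0)\|/(n\mu)$, needs $\mathcal O(p\log(2\kappa/\epsilon))$ \cite[Theorem 2.1]{Bubeck}. So for $\epsilon\le\min\{1/\kappa,1/2\}$,
\begin{align}\label{eq:classical}
\text{Cost}^\star=\mathcal O\big((\Delta c_c+c_g)\min\{\sqrt\kappa,p\}\log(1/\epsilon)\big).
\end{align}

\medskip\noindent
\textbf{Notation:} Norms are Euclidean and logarithms are natural. The constants in $\mathcal O$, $\Omega$ and $\Theta$ are absolute.

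\section{A Lower Bound for All Deterministic Methods}
\label{sec:lower}

We construct an adversary for the alternating game. Let $\Lambda=\log(3pN)$, assume that $\Lambda\le p/400$, and set
\begin{gather*}
\gamma=\frac{100\Lambda}{p},\qquad q_0=\frac{k-1}{k+1},\qquad q=q_0-\gamma,\\
\eta=3\sqrt{\Lambda/p},\qquad \omega_t^2=\sum_{j\ge t}q^{2j}=\frac{q^{2t}}{1-q^2}.
\end{gather*}
Then $p\ge400$, $1/4\le q\le1-\gamma$ and $\eta^2=0.09\gamma$.

\emph{The hidden solution.} The adversary draws unit vectors $v_1,v_2,\dots$. For $t<T$, the vector $v_t$ is drawn after stage $t$. The others are drawn after $\hat x$ is announced. For $1\le t\le\infty$ and $\sigma=\pm1$, let
\begin{gather*}
X_t=\sum_{j<t}q^jv_j,\qquad Y_t=\sum_{j<t}(-q)^jv_j,\\
u_t^\sigma=\frac{kX_t-\sigma Y_t}{\ell},\qquad y_t^\sigma=\sigma Y_t-\frac{X_t}{k}.
\end{gather*}
We drop the superscript when $\sigma$ is clear. Note that $\ell(X_t-u_t)=y_t$. The solution will be $X_\infty$.

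To draw $v_j$, let $m=\lfloor p/4\rfloor$ and $D=\lceil p/2\rceil$. Choose $D$ orthonormal vectors that are orthogonal to $X_j$, to $Y_j$, to the preceding $m$ vectors $v_i$ and, if $j\ge T$, to $\hat x$. This is possible because $D+m+3\le p$. Let $v_j$ be their sum with independent uniform signs, divided by $\sqrt D$.

\emph{The oracle.} For each of the two functions, the adversary keeps a list of affine functions, called \emph{cuts}, and a list of pairs $(z,w)\in\R^p\times\R$, called \emph{ceilings}. An affine function $a$ \emph{respects} the ceiling $(z,w)$ if $a(z)\le w$. All lists start empty. Fix numbers
\begin{align*}
\gamma\omega_T^2/16\ge\theta_1>\theta_2>\dots>\theta_N>0 .
\end{align*}
Stage $t$ uses only the lists of $\sigma=(-1)^t$. It begins by adding the \emph{anchor} ceiling $(u_t,-\gamma\omega_t^2/4)$. If the $i$th query $\psi_i$ of the game lies in this stage, it is processed as follows.
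\begin{enumerate}
\item Let $B_t$ be the closed ball of radius $\eta\omega_t$ about $y_t$. Define
\begin{align}\label{eq:E}
E_i(z)=\max_{y\in B_t}\ \min_{(z',w')}\ w'+\ip{y}{z-z'},
\end{align}
where the minimum is over the current ceilings. This is the upper envelope of the affine functions that have slope in $B_t$ and respect all current ceilings.
\item Let $\tilde H_i$ be the maximum of $E_i+\theta_i$ and the existing cuts. Let $x_i$ minimize $\Mor[\tilde H_i]+\psi_i$, and let $z_i$ be its proximal point.
\item Choose an affine tangent $a_i$ to $E_i$ at $z_i$ such that $\ell(x_i-z_i)\in\partial H_i(z_i)$, where $H_i$ is the maximum of $a_i+\theta_i$ and the existing cuts.
\item Add the cut $a_i+\theta_i$ and the ceiling $(z_i,w_i)$, where $w_i=E_i(z_i)$. Answer with $x_i$ and the germ of $\Mor[H_i]$ at $x_i$.
\end{enumerate}

Step 3 is possible. By \eqref{eq:prox}, the vector $\ell(x_i-z_i)$ is a convex combination of slopes of active cuts and, if $E_i+\theta_i$ is active at $z_i$, of one subgradient of $E_i$. We take that subgradient as the slope of $a_i$, or any subgradient if $E_i+\theta_i$ is inactive. The functions $\Mor[H_i]$ and $\Mor[\tilde H_i]$ then have the same gradient at $x_i$, so $x_i$ also minimizes $\Mor[H_i]+\psi_i$.

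Every subgradient of $E_i$ lies in $B_t$, and $E_i(z')\le w'$ for every current ceiling. Therefore $a_i$ respects all earlier ceilings, and its slope is $y_t+e_i$ with $\|e_i\|\le\eta\omega_t$.

All arbitrary choices are made by fixed rules. Everything in stage $t$ is thus a function of the finitely many signs that determine $v_1,\dots,v_{t-1}$.

\subsection{Analysis of the Adversary}

\begin{lem}\label{lem:geom}
\textbf{(Geometry of the hidden solution)} We have $\|X_\infty\|=\omega_1$, $\|\hat x-X_\infty\|\ge\omega_T$, and $\|y_t^\sigma\|\le\frac32\omega_1$ for all $t$ and $\sigma$. Moreover, if $\sigma=(-1)^t$, then
\begin{align}
|\ip{y_t}{u_\infty-u_t}|&\le\gamma\omega_t^2/16,\label{eq:g1}\\
\ip{y_\infty}{u_\infty-u_t}&\ge\gamma\omega_t^2/4.\label{eq:g2}
\end{align}
\end{lem}

\begin{proof}
Write $u_t=\sum_{j<t}\alpha_jv_j$ and $y_t=\sum_{j<t}\beta_jv_j$. With $\chi_j=\sigma(-1)^j$,
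\begin{align*}
\alpha_j=q^j(k-\chi_j)/\ell,\qquad \beta_j=q^j(\chi_j-1/k).
\end{align*}
Since $k\ge3$, both are at most $\frac32q^j$ in absolute value. The vector $v_j$ is orthogonal to $X_j$, $u_j$ and $y_j$, and to $\hat x-X_j$ when $j\ge T$. The first three claims follow from the Pythagorean theorem.

For $j\ge t$ we have $\ip{y_t}{v_j}=-\sum_{t\le i<j}\beta_i\ip{v_i}{v_j}$. This vanishes if $j\le t+m$, and its absolute value is always at most $\frac32q^t/(1-q)$. Therefore
\begin{align*}
|\ip{y_t}{u_\infty-u_t}|\le\frac{9\,q^{2t+m+1}}{4(1-q)^2}\le\frac{9\,q^{m+1}}{2\gamma}\,\omega_t^2\le\frac{\gamma\omega_t^2}{16}.
\end{align*}
The last step uses $q^{m+1}\le e^{-\gamma p/4}\le p^{-25}$ and $\gamma\ge100/p$. This proves \eqref{eq:g1}, and the same argument gives the same bound for $|\ip{u_t}{y_\infty-y_t}|$.

The product $\alpha_j\beta_j$ equals $q_0q^{2j}$ if $\chi_j=1$ and $-q^{2j}/q_0$ otherwise. Since $\chi_t=1$, orthogonality gives
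\begin{align*}
\ip{y_\infty}{u_\infty}-\ip{y_t}{u_t}&=\sum_{j\ge t}\alpha_j\beta_j\\
&=\frac{q_0^2-q^2}{q_0(1+q^2)}\,\omega_t^2\ge\frac{\gamma\omega_t^2}{2}.
\end{align*}
Subtracting $\ip{u_t}{y_\infty-y_t}$ yields \eqref{eq:g2}.
\end{proof}

\begin{lem}\label{lem:residual}
\textbf{(One residual per query)} If query $i$ lies in stage $t$, there is a convex combination $(\bar z_i,\bar w_i)$ of earlier ceilings of the same function such that, with $r_i=z_i-\bar z_i$,
\begin{align*}
w_i=\bar w_i+\ip{y_t}{r_i}+\eta\omega_t\|r_i\| .
\end{align*}
\end{lem}

\begin{proof}
The minimum in \eqref{eq:E} may be taken over the convex hull of the ceilings. By the minimax theorem, it can then be exchanged with the maximum. The maximum of $\ip yr$ over $B_t$ is $\ip{y_t}r+\eta\omega_t\|r\|$.
\end{proof}

Lemma \ref{lem:residual} is the key step. The queries may span the whole space and may cluster at many scales. Nevertheless, each query requires the future directions to avoid just one vector $r_i$, at a relative precision that does not depend on the earlier queries.

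\begin{lem}\label{lem:corr}
\textbf{(Small correlations)} With positive probability, every query $i$ satisfies
\begin{align}
\ip{y_\infty-y_t}{r_i}&\le\eta\omega_t\|r_i\|,\label{eq:c1}\\
\ip{u_\infty-u_t}{e_i}&\le\eta\omega_t\|e_i\|,\label{eq:c2}
\end{align}
where $t$ is its stage and $\sigma=(-1)^t$.
\end{lem}

\begin{proof}
Condition on the signs drawn before stage $t$, which fix $r_i$ and $e_i$. For a fixed vector $r$ and $j\ge t$, the inequality $\cosh x\le e^{x^2/2}$ gives
\begin{align*}
\mathbb E\big[e^{\lambda\ip{v_j}{r}}\,\big|\,\text{earlier signs}\big]\le e^{\lambda^2\|r\|^2/(2D)}\le e^{\lambda^2\|r\|^2/p}.
\end{align*}
Iterating over $j$ and using bounded convergence,
\begin{align*}
\mathbb E\, e^{\lambda\ip{y_\infty-y_t}{r_i}}\le\exp\big(9\lambda^2\omega_t^2\|r_i\|^2/(4p)\big).
\end{align*}
By Chernoff's bound, \eqref{eq:c1} fails with probability at most $e^{-\eta^2p/9}=e^{-\Lambda}$. The same holds for \eqref{eq:c2}. Finally, $2Ne^{-\Lambda}<1$.
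\end{proof}

Fix an outcome for which the conclusion of Lemma \ref{lem:corr} holds. For each $\sigma$, let $H^\sigma$ be the maximum of all its cuts and of the affine function
\begin{align*}
a_\infty^\sigma(z)=\ip{y_\infty^\sigma}{z-u_\infty^\sigma}.
\end{align*}
The hard instance is $\phi_\sigma=\Mor[H^\sigma]$.

\begin{lem}\label{lem:consistent}
\textbf{(Consistency)} All answers of the adversary are correct for $\phi_+$ and $\phi_-$, and $X_\infty$ minimizes \eqref{eq:F}.
\end{lem}

\begin{proof}
Fix $\sigma$. We first show by induction that $a_\infty$ respects every ceiling. For an anchor, this is \eqref{eq:g2}. For the ceiling created by query $i$ in stage $t$, the induction hypothesis gives $a_\infty(\bar z_i)\le\bar w_i$. By \eqref{eq:c1} and Lemma \ref{lem:residual},
\begin{align*}
a_\infty(z_i)&=a_\infty(\bar z_i)+\ip{y_\infty}{r_i}\\
&\le\bar w_i+\ip{y_t}{r_i}+\eta\omega_t\|r_i\|=w_i .
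\end{align*}

Now $H_i(z_i)\ge w_i+\theta_i$. A later cut $a_j+\theta_j$ is at most $w_i+\theta_j$ at $z_i$, and $a_\infty$ is at most $w_i$ there. These finitely many functions are thus strictly below $H_i$ at $z_i$, so $H^\sigma=H_i$ near $z_i$. Hence $\phi_\sigma=\Mor[H_i]$ near $x_i$. The reported germ is correct, and by convexity $x_i$ minimizes $\phi_\sigma+\psi_i$.

Next, $a_i$ respects the anchor of its stage $t$. By \eqref{eq:g1} and \eqref{eq:c2},
\begin{align*}
a_i(u_\infty)+\theta_i&\le-\tfrac14\gamma\omega_t^2+\ip{y_t+e_i}{u_\infty-u_t}+\theta_i\\
&\le\big(-\tfrac14+\tfrac1{16}+0.09+\tfrac1{16}\big)\gamma\omega_t^2<0 .
\end{align*}
So $H^\sigma(u_\infty)=a_\infty(u_\infty)=0$ and $y_\infty\in\partial H^\sigma(u_\infty)$. Since $\ell(X_\infty-u_\infty)=y_\infty$, relation \eqref{eq:prox} gives
\begin{align*}
\nabla\phi_\sigma(X_\infty)=y_\infty^\sigma=\sigma Y_\infty-X_\infty/k .
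\end{align*}
Summing over $\sigma$ shows that $\nabla F(X_\infty)=0$.
\end{proof}

\begin{thm}\label{thm:game}
\textbf{(Alternating game)} Let $k\ge3$ and $\Lambda=\log(3pN)\le p/400$. For every deterministic player there is an instance with $\|x^\star\|=\omega_1$ and
\begin{align*}
\|\hat x-x^\star\|\ge\Big(\frac{k-1}{k+1}-\frac{100\Lambda}{p}\Big)^{T-1}\|x^\star\| .
\end{align*}
\end{thm}

\begin{proof}
By Lemma \ref{lem:consistent} and induction on the queries, the player behaves on the fixed instance $\phi_\pm$ exactly as it did against the adversary. Lemma \ref{lem:geom} gives the bound, since $\omega_T=q^{T-1}\omega_1$.
\end{proof}

\subsection{Consequences for Networks}

Let $S_+$ and $S_-$ be two sets of $s$ agents each, at graph distance $\delta\ge1$, and define
\begin{align*}
\kappa_s=1+2s(\kappa-1)/n .
\end{align*}
For two agents, $\delta=1$ and $\kappa_s=\kappa$.

\begin{thm}\label{thm:network}
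\textbf{(Distance to the optimal solution)} Suppose that $\kappa_s\ge9$ and $\Lambda=\log(3pn\tau_g)\le p/400$. For every deterministic algorithm there is an instance satisfying Assumption \ref{as:main}, with $x^\star\ne0$, on which
\begin{align*}
\|\hat x-x^\star\|\ge\Big(\frac{\sqrt{\kappa_s}-1}{\sqrt{\kappa_s}+1}-\frac{100\Lambda}{p}\Big)^{b}\|x^\star\|,
\end{align*}
where $b=\min\{\lfloor\tau_c/\delta\rfloor+1,\ \tau_g\}$.
\end{thm}

\begin{proof}
Let $k=\sqrt{\kappa_s}$ and $A=n\mu k/(2s)$, so that $A\ell=L-\mu$. Give each agent in $S_\sigma$ the function $\frac\mu2\|x\|^2+A\phi_\sigma(x)$, and give all other agents $\frac\mu2\|x\|^2$. Then Assumption \ref{as:main} holds and $h=sAF$. A query $\psi$ by an agent in $S_\sigma$ is answered by the strongly convex query $(\psi+\frac\mu2\|\cdot\|^2)/A$ to $\phi_\sigma$.

Assign a computation step that is preceded by exactly $j$ communication steps to block $\lfloor j/\delta\rfloor$. At most $b$ blocks are nonempty. Fewer than $\delta$ communication steps separate two computation steps of the same block. Hence the queries of $S_+$ in a block do not depend on the answers given to $S_-$ in that block, and conversely.

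A player can therefore simulate each block by serving one set completely and then the other, in either order. It serves $S_-$ first in the first nonempty block and reverses the order from each nonempty block to the next. This takes at most $b+1$ stages and $n\tau_g$ queries. After padding with dummy queries and stages, Theorem \ref{thm:game} applies.
\end{proof}

For two agents, the leading term of the rate is sharp. Peaceman--Rachford splitting contracts by $(\sqrt\kappa-1)/(\sqrt\kappa+1)$ with each reflected proximal step \cite{GB}, and each such step needs one message.

\begin{cor}\label{cor:work}
\textbf{(Work complexity)} Under the conditions of Theorem \ref{thm:network}, every $\epsilon$-accurate algorithm has $\tau_g\ge\Gamma$ and $\tau_c\ge\delta(\Gamma-1)$, where
\begin{align*}
\Gamma=\frac18\min\Big\{\sqrt{\kappa_s},\ \frac{p}{50\Lambda}\Big\}\log\frac1\epsilon .
\end{align*}
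If $\epsilon\le e^{-6}$, then $\Gamma\ge2$ and so $\tau_c\ge\delta\Gamma/2$.
\end{cor}

\begin{proof}
We must have $q^b\le\epsilon$. Since $q\ge1/4$,
\begin{align}\label{eq:logq}
\log(1/q)\le2(1-q)\le4(1/k+50\Lambda/p).
\end{align}
Hence $b\ge\Gamma$. The last claim holds because the minimum in $\Gamma$ is at least $3$.
\end{proof}

\begin{cor}\label{cor:cost}
\textbf{(Optimal cost)} Let $\kappa_s\ge9$, $\epsilon\le\min\{1/\kappa,e^{-6}\}$ and
\begin{align*}
\Lambda_0=\log\big(np(1+c_c/c_g)\log(1/\epsilon)\big).
\end{align*}
There is an absolute constant $c>0$ such that, if $\Lambda_0\le cp$,
\begin{align*}
\mathrm{Cost}^\star=\Omega\big((\delta c_c+c_g)\min\{\sqrt{\kappa_s},p/\Lambda_0\}\log(1/\epsilon)\big).
\end{align*}
\end{cor}

\begin{proof}
By \eqref{eq:classical} and $\Delta\le n$, an optimal algorithm has $\tau_g=\mathcal O(np(1+c_c/c_g)\log(1/\epsilon))$. Hence $\Lambda=\mathcal O(\Lambda_0)$, and Corollary \ref{cor:work} applies.
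\end{proof}

On paths, cycles, grids of fixed dimension, stars and complete graphs, we can take $s=\Omega(n)$ and $\delta=\Omega(\Delta)$. Corollary \ref{cor:cost} then matches \eqref{eq:classical} up to a constant if $\sqrt\kappa\le p/\Lambda_0$, and up to $\mathcal O(\Lambda_0)$ otherwise. If $\kappa\ge np^2$, the choice $s=1$, $\delta=\Delta$ gives a match up to $\mathcal O(\Lambda_0)$ on every network.

\section{DEEP-CUT$^K$: A Method That Attains the Bound}
\label{sec:upper}

The lower bound leaves room to save a factor logarithmic in the amount of computation. We now show that two agents can save it. The idea is to work in a space where it is known in advance which agent can cut off a given point. That agent can then make many cuts without consulting the other.

The agents first exchange their gradients at $0$, and output $0$ if $\nabla h(0)=0$. Otherwise they move a linear term from $f_1$ to $f_2$ and rescale, so that $\nabla f_1(0)=0$, $L=1$ and $\|\nabla h(0)\|=2/\kappa$. Then $1/\kappa\le\|x^\star\|\le1$. Let $y^\star=\nabla f_1(x^\star)=-\nabla f_2(x^\star)$. The method localizes the point
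\begin{align*}
\zeta^\star=(x^\star,y^\star,\ip{x^\star}{y^\star})\in\R^{2p+1},
\end{align*}
whose norm is less than $2$.

Set $\sigma_1=1$ and $\sigma_2=-1$. A point $\zeta=(x,y,\nu)$ \emph{belongs to agent $i$} if $\sigma_i(\nu-\ip xy)\le0$, so every point belongs to some agent. To cut at a point $\zeta$ that belongs to it, agent $i$ computes $g=\sigma_i\nabla f_i(x)$ and keeps the halfspace on which
\begin{align*}
C(x',y',\nu')=\sigma_i\big(\nu'-\ip{x'}g-\ip x{y'}+\ip xg\big)
\end{align*}
is nonnegative. Direct substitution and strong convexity give
\begin{align}
C(\zeta)&=\sigma_i(\nu-\ip xy)\le0,\label{eq:cut1}\\
C(\zeta^\star)&=\ip{x^\star-x}{\nabla f_i(x^\star)-\nabla f_i(x)}\nonumber\\
&\ge\|x^\star-x\|^2/\kappa.\label{eq:cut2}
\end{align}

The \emph{depth} of a point in a convex body $P$ is the infimum of $\vol(P\cap G)/\vol(P)$ over closed halfspaces $G$ that contain the point. By Gr\"unbaum's theorem \cite{Grunbaum}, the centroid has depth at least $1/e$.

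Fix an integer $K\ge8$. DEEP-CUT$^K$ starts with the ball $P$ of radius $3$ about the origin, and the agents take turns. In its turn, an agent repeatedly chooses a point that belongs to it and has depth at least $1/K$ in the current $P$, and cuts $P$ there. The turn ends when no such point exists, or after $\lceil K\log K\rceil$ cuts. The agent then sends its cuts in one communication step. No further cuts are made if $P$ has zero volume. After
\begin{align*}
J=1+\Big\lceil\frac{2(2p+1)\log(18\kappa^4/\epsilon^2)}{\log K}\Big\rceil
\end{align*}
pairs of turns, both agents evaluate their functions at all queried points $x$. They exchange the values and output the point with the least value of $h$.

\subsection{Convergence Analysis of DEEP-CUT$^K$}

\begin{lem}\label{lem:volume}
\textbf{(Volume reduction)} Each pair of turns multiplies the volume of $P$ by at most $e/K$.
\end{lem}

\begin{proof}
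By \eqref{eq:cut1}, each cut removes at least a fraction $1/K$ of the volume. The claim follows if either turn makes $\lceil K\log K\rceil$ cuts, or if the volume becomes zero.

Otherwise, let $P_1$ and $P_2$ be the bodies after the turns of agents 1 and 2. The centroid of $P_2$ has depth at least $1/e\ge1/K$ in $P_2$. Since agent 2 has stopped, the centroid does not belong to it, and so belongs to agent 1. Since agent 1 had stopped, its depth in $P_1$ is less than $1/K$. Thus some closed halfspace $G$ containing it satisfies
\begin{align*}
\vol(P_2)/e\le\vol(P_2\cap G)\le\vol(P_1\cap G)<\vol(P_1)/K,
\end{align*}
which proves the claim.
\end{proof}

\begin{thm}\label{thm:upper}
\textbf{(Work complexity of DEEP-CUT$^K$)} Suppose that Assumption \ref{as:main} holds with $n=2$, and let $8\le K\le e^p$ and $\epsilon\le1/2$. Then DEEP-CUT$^K$ is $\epsilon$-accurate, with
\begin{align*}
\tau_c=\mathcal O\Big(\frac{p\log(\kappa/\epsilon)}{\log K}\Big),\qquad\tau_g=\mathcal O\big(Kp\log(\kappa/\epsilon)\big).
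\end{align*}
\end{thm}

\begin{proof}
The counts follow from $\tau_c=\mathcal O(J)$ and $\tau_g=\mathcal O(JK\log K)$.

Points of positive depth lie in $P$, so each cut has $\|x\|\le3$ and $\|g\|\le5$. The gradient of $C$ therefore has norm at most $6$. Suppose that every queried $x$ satisfies $\|x-x^\star\|>\epsilon\kappa^{-3/2}$. By \eqref{eq:cut2}, the ball of radius $\epsilon^2/(6\kappa^4)$ about $\zeta^\star$ is never cut. The final volume is then at least $(\epsilon^2/(18\kappa^4))^{2p+1}$ times the initial one. But Lemma \ref{lem:volume} bounds this ratio by $(e/K)^J\le K^{-J/2}$, which is smaller.

Hence some queried point is within $\epsilon\kappa^{-3/2}$ of $x^\star$. The output has no larger value of $h$. By smoothness and strong convexity, $\|\hat x-x^\star\|\le\sqrt\kappa\cdot\epsilon\kappa^{-3/2}\le\epsilon\|x^\star\|$.
\end{proof}

Combining the two bounds gives the exchange rate between computation and communication.

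\begin{cor}\label{cor:exchange}
\textbf{(Optimal trade-off)} There are absolute constants $c_0,C_0>0$ such that the following hold for $n=2$, $\kappa\ge9$ and $\epsilon\le\min\{1/\kappa,e^{-6}\}$.

(i) If $C_0(p\log(1/\epsilon))^2\le Q\le e^{c_0p}$, the least number of communication steps of a deterministic $\epsilon$-accurate algorithm with $\tau_g\le Q$ is
\begin{align*}
\Theta\Big(\min\Big\{\sqrt\kappa,\ \frac p{\log Q}\Big\}\log\frac1\epsilon\Big).
\end{align*}

(ii) If $C_0\,p\log(1/\epsilon)\le c_c/c_g\le e^{c_0p}$, then
\begin{align*}
\mathrm{Cost}^\star=\Theta\Big(c_c\min\Big\{\sqrt\kappa,\ \frac p{\log(c_c/c_g)}\Big\}\log\frac1\epsilon\Big).
\end{align*}
\end{cor}

\begin{proof}
The lower bounds are Corollaries \ref{cor:work} and \ref{cor:cost}, since $\Lambda=\mathcal O(\log Q)$ in (i) and $\Lambda_0=\mathcal O(\log(c_c/c_g))$ in (ii). If the minimum is $\sqrt\kappa$, accelerated gradient descent gives the upper bounds. Otherwise apply Theorem \ref{thm:upper}, with $K=\lceil Q^{1/4}\rceil$ in (i) and $K=\lceil\sqrt{c_c/c_g}\rceil$ in (ii).
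\end{proof}

\section{Parallel Convex Optimization}
\label{sec:parallel}

We now consider Nemirovski's model. A deterministic algorithm makes $R\ge1$ rounds of $K$ simultaneous queries to one convex function. Each query is a point, and the answer is the germ there. The \emph{error} is the value at the output minus the minimum over the domain. The \emph{ball class} consists of the convex $1$-Lipschitz functions on the unit ball. The \emph{cube class} of \cite{Nem94} consists of the continuous convex functions from $[-1,1]^p$ to $[0,1]$.

\begin{thm}\label{thm:parhigh}
\textbf{(High accuracy)} Let $\Lambda=\log(6pKR)\le p/400$. Suppose that an algorithm guarantees error $\epsilon\le p^{-2}$ on the ball class, or error $\epsilon\le p^{-4}$ on the cube class. Then
\begin{align*}
R\ge\frac{p\log(1/\epsilon)}{1600\,\Lambda}.
\end{align*}
\end{thm}

\begin{proof}
Let $k=p/(50\Lambda)\ge8$, and run the algorithm on a rescaling of $F$ from \eqref{eq:F}. A query to $F$ is answered by querying $\phi_+$ and $\phi_-$ with the indicator of the point. Reversing the order of the two functions in successive rounds gives a player with $N=2KR$ and $T=R+1$. Theorem \ref{thm:game}, strong convexity and \eqref{eq:logq} give
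\begin{align*}
F(\hat x)-F(x^\star)\ge\|\hat x-x^\star\|^2/k\ge e^{-16R/k}\omega_1^2/k .
\end{align*}
It remains to choose the rescaling, which may depend on the known number $\omega_1$. By Lemma \ref{lem:geom}, all slopes of $H^\sigma$ have norm at most $(\frac32+\eta)\omega_1$, so $\phi_\sigma$ is $2\omega_1$-Lipschitz. Hence $F(\omega_1x)/(5\omega_1^2)$ is in the ball class, and $\epsilon\ge e^{-16R/k}/p$.

For the cube class, note that $\phi_\sigma(x^\star)=\|y_\infty^\sigma\|^2/(2\ell)$, so $0\le F(x^\star)\le\omega_1^2$. On $[-\omega_1,\omega_1]^p$ we thus have
\begin{align*}
0\le F\le(1+8\sqrt p+p/8)\,\omega_1^2\le p\,\omega_1^2 .
\end{align*}
Hence $F(\omega_1x)/(p\omega_1^2)$ is in the cube class, and $\epsilon\ge e^{-16R/k}/p^2$. In both cases, $16R/k\ge\frac12\log(1/\epsilon)$.
\end{proof}

For moderate accuracy we choose the ceilings differently, using the fact that the queries of a round arrive together. We need two facts about a standard Gaussian vector $G$ in $\R^p$. First, for a closed set $\mathcal C$ and $r>0$ \cite{Maurey},
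\begin{align}\label{eq:conc}
\mathbb P(G\in\mathcal C)\,\mathbb P(\operatorname{dist}(G,\mathcal C)\ge r)\le e^{-r^2/4}.
\end{align}
Second, let a matrix have $T\le p$ independent copies of $G$ as columns. Its singular values are within $\sqrt T+\lambda$ of $\sqrt p$, except with probability $2e^{-\lambda^2/2}$ \cite[Theorem II.13]{DS}.

\begin{thm}\label{thm:parlow}
\textbf{(Moderate accuracy)} Let $T=R+1$ and $N=KR+1$. If $T\le p/(128\log(4N))$, every deterministic algorithm has error at least $1/(9\sqrt T)$ on some function in the ball class.
\end{thm}

\begin{proof}
Treat the output as a query in round $T$, and number the queries $x_1,\dots,x_N$. Let $(x_0,w_0)=(0,0)$. Recursively, define
\begin{align*}
D_i(y)=\ip y{x_i}-\max_{0\le j<i}\big(\ip y{x_j}-w_j\big),
\end{align*}
and choose a quantile $w_i$ such that
\begin{align*}
\mathbb P(D_i(G)>w_i)\le\frac1{4N}\le\mathbb P(D_i(G)\ge w_i).
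\end{align*}
Let $\mathcal C_i=\{y:D_i(y)\ge w_i\}$. The sets $\mathcal C_i$ of a round are known before that round is answered. For $y_i\in\mathcal C_i$, the affine function $a_i(x)=w_i+\ip{y_i}{x-x_i}$ satisfies $a_i(x_j)\le w_j$ for all $j<i$. The case $j=0$ gives $a_i(x)\le\ip{y_i}x$. With $y_i$ chosen below, let
\begin{align*}
f=\frac1{2\sqrt p}\max_{1\le i\le N}(a_i+\theta_i),
\end{align*}
where $\frac1{36}\sqrt{p/T}\ge\theta_1>\dots>\theta_N>0$. The terms with index greater than $i$ are strictly inactive at $x_i$. So the germ at $x_i$ can be reported as soon as $y_1,\dots,y_i$ are chosen.

We claim that $w_i\ge0$. The set of $y$ with $D_j(y)\le w_j$ for all $j$ has Gaussian measure at least $3/4$. On this set, by induction, every maximum in the definition of $D_j$ is zero, so $\ip y{x_i}\le w_i$. The set meets the halfspace $\ip y{x_i}\ge0$, which proves the claim. In particular, $f\ge0$ at the output.

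We now choose the slopes. Call a sequence $G_1,\dots,G_T$ \emph{bad} if its matrix has a singular value outside $[\frac12\sqrt p,\frac32\sqrt p]$. Given $G_1,\dots,G_t$, let $\pi_t$ be the probability that an independent Gaussian completion is bad. Since $T\le p/64$, we have $\pi_0\le2e^{-p/16}$.

Let $r=\sqrt{8\log(4N)}$. By \eqref{eq:conc}, a Gaussian vector $G_t$ is within distance $r$ of all sets $\mathcal C_i$ of round $t$ with probability at least $3/4$. By Markov's inequality, $\pi_t\le2\pi_{t-1}$ with probability at least $1/2$. Fix $G_t$ with both properties, and let $y_i$ be a nearest point of $\mathcal C_i$ to $G_t$. At the end, $\pi_T\le2^{T+1}e^{-p/16}<1$, so the sequence is not bad.

Since $r\le\frac14\sqrt{p/T}$, we have $\|y_i\|\le2\sqrt p$, and $f$ is $1$-Lipschitz. The bound on the least singular value gives a point $x$ with $\|x\|\le1$ and $\ip{G_t}x=-\frac12\sqrt{p/T}$ for all $t$. Then $a_i(x)\le-\frac14\sqrt{p/T}$ for all $i$, and so $f(x)\le-1/(9\sqrt T)$.
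\end{proof}

For $K$ and $1/\epsilon$ polynomial in $p$, the two theorems show that the deterministic round complexity of the ball class is $\min\{\epsilon^{-2},p\}$ up to logarithmic factors. The subgradient and center-of-gravity methods attain this with one query per round. At $\epsilon=p^{-1/2}$, the randomized method of \cite{BJLLS} needs only $p^{2/3}$ rounds up to logarithmic factors. That method therefore cannot be derandomized.

\section{Final Remarks and Future Work}
\label{sec:final}

For deterministic algorithms, local computation is a poor substitute for communication. On standard networks, the better of accelerated gradient descent and a cutting-plane method minimizes the cost \eqref{eq:cost} up to a factor logarithmic in the problem size and the price ratio. For two agents and expensive communication, DEEP-CUT$^K$ gains this remaining factor.

Several questions are left open. Our lower bounds do not cover randomized algorithms, and the comparison with \cite{BJLLS} shows that Theorem \ref{thm:parlow} is false for them. We do not know whether the logarithmic saving is available to many agents. For two agents, a logarithmic gap remains when the prices are comparable and $\sqrt\kappa$ exceeds $p/\log p$. Finally, we have counted only communication steps and oracle calls. We do not claim that the deep points used by DEEP-CUT$^K$ can be found efficiently.

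\end{document}
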